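\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Round}{Round}

\begin{document}
\title{Multilevel Pivoting with Almost Polynomial Growth\\ for Symmetric Indefinite Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Complete pivoting and its randomized variants bound the element growth in a block $LDL^T$ factorization by $n^{O(\log n)}$, and for complete pivoting this order is now known to be attained. We present a deterministic strategy, multilevel pivoting (MLP), that uses only symmetric interchanges and $1\times1$ and $2\times2$ pivots. For every nonsingular symmetric matrix of order $n$, its growth factors and its factor $L$ are bounded by $n^{C\cdot7^{\log^*n}}$, where $C$ is an absolute constant and $\log^*$ is the iterated logarithm. With Strassen's matrix multiplication the pivots are found in $O(n^3/\log n)$ operations, so the factorization costs $n^3/3+o(n^3)$. The same growth bound follows for Gaussian elimination with row and column interchanges on general matrices.
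\end{abstract}

\section{Introduction}

A dense symmetric indefinite system $Ax=b$ is usually solved through a factorization $\Pi A\Pi^T=LDL^T$, in which $L$ is unit lower triangular and $D$ has diagonal blocks of order one or two. The accuracy of the solution depends on the size of $L$ and of the Schur complements formed along the way. Both depend on the permutation $\Pi$.

The Bunch--Kaufman strategy \cite{BK} chooses $\Pi$ cheaply, but its growth can be exponential \cite{DT}. The Bunch--Parlett strategy \cite{BP} searches the whole Schur complement. Bunch \cite{Bunch} showed that its growth is within a polynomial factor of Wilkinson's bound $2\sqrt n\,n^{(\ln n)/4}$ for complete pivoting \cite{Wilkinson}. Feng, Xiao and Gu \cite{FXG}, following Melgaard and Gu \cite{MG}, replaced this search by a search in a Gaussian sketch. Their randomized complete pivoting (RCP) costs $n^3/3+o(n^3)$ operations, and their main theorem states that its column growth factor is at most $n^{(1/2+o(1))\ln n}$ with high probability.

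Later work has determined what greedy pivoting can achieve. Bisain, Edelman and Urschel \cite{BEU} lowered Wilkinson's bound to about $n^{0.21\ln n}$. Shah and Urschel \cite{SU} constructed matrices on which complete pivoting has growth $n^{(1/16-o(1))\log_2n}$, and proved a similar result for rook pivoting. They also proved that every nonsingular matrix has a row permutation with growth $O(n^2)$. That permutation comes from Strassen's coupling theorem, with no efficient method for finding it, and it does not preserve symmetry. Polynomial growth can be had by multiplying $A$ by random orthogonal matrices \cite{DGR,Urschel}, but the result is no longer a factorization of a permutation of $A$. To our knowledge, no polynomial-time pivoting strategy was known to have worst-case growth $n^{o(\log n)}$. For symmetric permutations, we know of no earlier proof that such an ordering exists.

In this paper we introduce multilevel pivoting (MLP) and prove in Theorem \ref{thm:main} that
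\[
\max\{\rho_{\rm elem},\ \rho_{\rm col},\ \|L\|_2\}\le n^{C\cdot7^{\log^*n}} .
\]
Here $\log^*n$ is the number of times $\log_2$ must be applied to $n$ to reach a number at most $1$. The exponent is eventually smaller than $\log\log\cdots\log n$ for any fixed number of logarithms. There is no failure probability, and with Strassen multiplication in the pivot search the leading cost is that of RCP.

MLP plans ahead on many scales. On each scale it selects a set of future pivots with nearly maximal determinant, and it penalizes the finer scales for leaving that set. The ingredients have a history. Controlling growth through determinants is Wilkinson's idea. Local maximization of a determinant is the basis of strong rank-revealing factorizations \cite{GE}, and its symmetric form with exchanges of one or two indices appears in \cite{MP}. Our rounding step is in the spirit of \cite{DR}, our masses are a form of ridge leverage scores \cite{AM}, and our exchange lemma is a symmetric relative of the exchange inequalities in \cite{DW,AV}.

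The result stops short of a polynomial bound, since the exponent is not constant. The constants are very large and the analysis is in exact arithmetic, so we do not propose MLP as a practical code.

Section \ref{sec:prelim} collects notation and two determinant inequalities. Section \ref{sec:alg} describes the algorithm. Section \ref{sec:analysis} bounds its growth and its cost, and Section \ref{sec:concl} lists what remains open.

\section{Preliminaries and Background}\label{sec:prelim}

\subsection{Notation}

All matrices being factored are real and symmetric, and $\|\cdot\|$ is the spectral norm. Singular values $\sigma_l$ are in decreasing order and are zero beyond the order of the matrix. An empty determinant equals $1$. Functions of vectors, and inequalities between vectors, are entrywise. For a positive vector $d$ put
\[
T[d]=\diag(d)^{1/2}\,T\,\diag(d)^{1/2}.
\]
We use two measures of size:
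\[
\Phi(T)=\ln|\det(I+\ii T)|=\tfrac12\sum_l\ln(1+\sigma_l(T)^2),\qquad \cN(T)=\sum_l\min\{1,\sigma_l(T)\}.
\]
No singular value increases when we pass to a submatrix, or to $T[d]$ with $d\le1$. A perturbation of rank $r$ changes the number of singular values above any threshold by at most $r$, and it changes $\cN$ by at most $r$. Setting $r$ rows and the same columns to zero is a perturbation of rank at most $2r$.

\subsection{The block $LDL^T$ factorization}

Let $A^{(k)}$ run over the Schur complements of the factorization, including $A$. As in \cite{FXG}, the element growth factor $\rho_{\rm elem}$ is the largest modulus of an entry of any $A^{(k)}$ divided by that of $A$. The column growth factor $\rho_{\rm col}$ is the same ratio for column $2$-norms. Both are at most $n\max_k\|A^{(k)}\|/\|A\|$.

For $P\subseteq[n]$ with $A_{PP}$ nonsingular, $A/P$ denotes the Schur complement on $[n]\setminus P$. Padded with zeros, $A/E$ differs from $A/P$ by a matrix of rank at most $|E\setminus P|$ when $P\subseteq E$. Given a vector $\pi$ of \emph{prices}, the value of a set $X$ is
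\[
f_\pi(X)=\ln|\det A_{XX}|-\sum_{i\in X}\pi_i .
\]
A set $E\supseteq P$ is \emph{$\eps$-optimal for $\pi$ over $P$} if $f_\pi(Y)\le f_\pi(E)+\eps$ for all $Y\supseteq P$.

Let $P\subseteq V$ with $A_{PP}$ and $A_{VV}$ nonsingular. Partition $(A/P)[e^{-\pi}]$ with the rows $V\setminus P$ first, and define its principal pivot transform:
\[
(A/P)[e^{-\pi}]=\begin{pmatrix}B&C^T\\ C&H\end{pmatrix},\qquad
T_\pi(P,V)=\begin{pmatrix}-B^{-1}&B^{-1}C^T\\ CB^{-1}&H-CB^{-1}C^T\end{pmatrix}.
\]
The standard formula for its principal minors (see \cite{Ts}) reads
\begin{equation}\label{eq:ppt}
\ln|\det T_\pi(P,V)_{FF}|=f_\pi(V\triangle F)-f_\pi(V)\qquad(F\subseteq[n]\setminus P).
\end{equation}
Adding a vector $x$ to $\pi$ replaces $T=T_\pi(P,V)$ by $T[d]$, where $d=e^{x}$ on $V$ and $d=e^{-x}$ off $V$.

\subsection{Two determinant inequalities}

\begin{lemma}\label{lem:round}
For symmetric $T$ and $\nu>0$, one can find a set $F=\Round(T,\nu)$ with
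\[
\ln|\det T_{FF}|\ge\Phi(T[\nu])-\sum_i\ln(1+\nu_i).
\]
\end{lemma}

\begin{proof}
The matrix $I+\ii\diag(\nu)T$ has determinant of modulus $e^{\Phi(T[\nu])}$, and its $i$th row is $e_i^T+\ii\nu_iT_{i,:}$. For $i=1,2,\dots$, replace this row by whichever of $e_i^T$ and $T_{i,:}$ gives the larger determinant in modulus. By linearity, step $i$ loses at most a factor $1+\nu_i$. The final determinant is $\det T_{FF}$, where $F$ is the set of indices at which $T_{i,:}$ was chosen.
\end{proof}

We record three consequences. If $T$ has order $N$ and $\nu$ is the constant $1/p$, then
\begin{equation}\label{eq:roundp}
|\det T_{FF}|\ge e^{-pN}|\det(pI+\ii T)|.
\end{equation}
If all principal minors of $T$ have modulus at most $e^\eps$, then for every $\nu>0$,
\begin{equation}\label{eq:phi}
\Phi(T[\nu])\le\eps+\|\nu\|_1 .
\end{equation}
Fix $\eta=10^{-5}$ from now on. If $T$ has order at most $k$ and its principal minors have modulus at most $e^{2\eta k}$, then \eqref{eq:phi} with $\nu=\eta$ shows that
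\begin{equation}\label{eq:count}
\text{at most $3\eta k$ singular values of $T$ are $\ge e/\eta$.}
\end{equation}

For a symmetric $T$ of order at most $n$, define
\[
\ell(T)_i=\min\{1,\phi(T)_{ii}\},\qquad
\phi(x)=2^{-s}+\sum_{l=0}^{s}2^{2-l}\frac{4^lx^2}{1+4^lx^2},\qquad s=\lceil\log_2n\rceil .
\]
Splitting the sum where $2^{-l}$ passes $|x|$ gives $\min\{1,|x|\}\le\phi(x)\le16\min\{1,|x|\}+1/n$.

\begin{lemma}\label{lem:lev}
We have $\|\ell(T)\|_1\le16\,\cN(T)+1$. For all $F$ and all $\theta\ge1$,
\[
|\det T_{FF}|\le e^{\Phi(T/\theta)}\,\theta^{|F|}\prod_{i\in F}\ell(T)_i .
\]
\end{lemma}

\begin{proof}
The first claim follows from the upper bound on $\phi$. For the second, write $T=GUG$, where $G=\min\{1,|T|\}^{1/2}$ and $U$ has singular values $\max\{1,\sigma_l(T)\}$. A QR factorization of $G_{:,F}$ gives
\[
|\det T_{FF}|\le\det\big((G^2)_{FF}\big)\prod_{l\le|F|}\sigma_l(U).
\]
By Hadamard's inequality the first factor is at most $\prod_{i\in F}\ell(T)_i$. Finally, $\max\{1,\sigma\}\le\theta(1+\sigma^2/\theta^2)^{1/2}$.
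\end{proof}

\section{Multilevel Pivoting Algorithm}\label{sec:alg}

One \emph{pass} of MLP divides the rows into pivot blocks of order at most $n^{1-\delta}$, rounded up. Each block is then ordered recursively.

A pass is a tree of \emph{calls}. A call first computes a \emph{plan}, which is a set of rows of nearly maximal value. It then has the plan eliminated by children of half its size. A child may take rows outside the plan, but pays a penalty for them. The penalties along a branch add up to the logarithm of the growth bound, so they should be small. On the other hand, a small penalty lets the plan lose a little of its value on every level, and these losses accumulate. We therefore use a constant penalty on most levels and larger penalties on sparse sets of levels, where the accumulated loss is reset.

\subsection{Levels and parameters}

Fix a large constant $c_0$, then a small constant $\delta>0$, then a large constant $n_0$. Matrices of order at most $n_0$ are factored by the Bunch--Parlett algorithm. For $n>n_0$ put $b=\lceil n^{1-\delta}\rceil$ and $k_j=2^jb$, and let $J$ be least with $k_J\ge n$. The \emph{levels} are $0,1,\dots,J$.

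Define words over the alphabet $\{0,1,2,\dots\}$ as follows. The word $\cW_0$ is empty, and
\[
R_t=|\cW_t|+1,\qquad \cW_{t+1}=(t\,\cW_t)^{2^{R_t}}\,t ,
\]
where the exponent denotes repetition. Thus $R_0=1$ and $R_{t+1}=2^{R_t}R_t+2\ge4R_t$. Let $\tau$ be least with $R_{\tau+1}>J$, so that $R_\tau\le J$ and $\tau\le\log^*n$. The \emph{tier} of level $j\ge1$ is the $j$th letter of $\cW_{\tau+1}$. Level $0$ has tier $\tau+1$.

For a level $j\ge1$ of tier $t$, let $j^-$ be the largest level below $j$ whose tier is at least $t$. There are two cases.
\begin{itemize}
\item Level $j$ is the first letter of a copy of $\cW_{t+1}$. Then $j^-=j-1$ has tier $t+1$, and we call $j$ a \emph{junction}.
\item Otherwise $j^-=j-R_t$ has tier $t$, and we call $j$ \emph{regular}. If $t\ge1$, then $j^-+1$ is a junction.
\end{itemize}
The chain $j,j^-,(j^-)^-,\dots$ ends at $0$. Its tiers never decrease, and it contains at most $2^{R_t}+1$ levels of any tier $t$.

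Put $h_0=c_0$ and $a_0=h_0+1+\ln(2n^2)$. For a level $j\ge1$ of tier $t$, put
\begin{equation}\label{eq:param}
h_j=c_0R_t,\quad a_j=h_j+1,\quad
K_j=5\sum_{j^-\le i<j}a_i+\sum_{j^-<i<j}\kappa_i,\quad \kappa_j=5K_j+4h_j .
\end{equation}
On all levels let $p_j=e^{-h_j}$. For $0\le i<J$, let $\kappa'_i=\kappa_l$ if $i=l^-$ for some level $l>i+1$, and let $\kappa'_i=0$ otherwise. There is at most one such $l$. Finally put
\[
g_i=5a_i+\kappa_{i+1}+\kappa_i',\qquad \Gamma=\sum_{i<J}g_i .
\]

\subsection{Computing a plan}

Let $P$ be the set of rows eliminated so far. Vectors are considered only on rows outside $P$. Besides a price $\pi_i$, each row has a \emph{mass} $\mu_i\in(0,1]$ and a \emph{weight} $w_i=\mu_ie^{-\pi_i}$. Masses let us certify that a plan is nearly optimal without searching over all sets.

\medskip\noindent\textbf{Algorithm 1: Plan$(j,P,\pi,\mu)$.} This creates a call $v$ on level $j$ with $P_v=P$.
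\begin{enumerate}
\item Put $w=\mu e^{-\pi}$, $\widehat S=(A/P)[w]$, $\mu^\circ=\max\{\mu,\ell(\widehat S)\}$ and $\pi^\circ=\ln(\mu^\circ/w)$. Set $V=P$.
\item Put $T=T_{\pi^\circ}(P,V)$. Put $\nu=p_j$ on $V\setminus P$ and $\nu=p_j\mu^\circ$ off $V$. Let $F=\Round(T,\nu)$. If $\ln|\det T_{FF}|>p_jk_j$, replace $V$ by $V\triangle F$ and repeat this step.
\item Put $\widehat T=T[\nu]$, $\eps_v=\Phi(\widehat T)$ and $V_v=V$. Define
\[
\begin{array}{lll}
\mu_v=1,&\pi_v=\pi^\circ-h_j-1&\text{on }V\setminus P,\\[2pt]
\mu_v=\max\{\nu,\ell(\widehat T)\},&\pi_v=\pi^\circ+\ln(\mu_v/\nu)+1&\text{off }V.
\end{array}
\]
\item Only if $j=0$: while some $F\subseteq[n]\setminus P$ with $|F|\le2$ has $f_{\pi_v}(V_v\triangle F)>f_{\pi_v}(V_v)+\ln n$, replace $V_v$ by $V_v\triangle F$. Then lower $\pi_v$ by $\ln(2n^2)$ on $V_v$, and raise it by the same amount off $V_v$.
\end{enumerate}
We write $w_v=\mu_ve^{-\pi_v}$ and $f_v=f_{\pi_v}$.

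\subsection{Executing a plan}

Multiply $A$ by a scalar so that $\|A^{-1}\|<e^{-\Gamma}$. This affects neither the growth factors nor $L$. The pass starts with $P=\emptyset$ and executes the \emph{root}, a call on level $J$ with plan $[n]$, prices $0$ and masses $1$. The \emph{partners} of a call on level $j\ge1$ are its descendants on level $j^-$.

\medskip\noindent\textbf{Algorithm 2: Execute$(u)$}, for $u$ on level $j$.

\smallskip\noindent If $j=0$, output the pivot block $V_u\setminus P$, set $P=V_u$, and return. Otherwise set the \emph{working plan} $X_u=V_u$, put $m=\lfloor k_j/2000\rfloor$, and repeat the following steps.
\begin{enumerate}
\item Let $W=X_u\setminus P$, and let $B$ be the block of $(A/P)[e^{-\pi_u}]$ on $W$. Split $W$ into $16$ parts whose sizes differ by at most one. Find a number $\sigma$ and a union $Q$ of two parts such that $\sigma_{m+1}(B_{QQ})\ge\sigma/2$, and $\sigma_{m+1}(B_{Q'Q'})\le\sigma$ for every union $Q'$ of two parts.
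\item Define the \emph{shift} $\lambda=\max\{\ln\sigma-2a_{j-1},\,-K_j\}$ and the prices
\[
\pi=\pi_u+\lambda+4a_{j-1}\one_{W\setminus Q}+\kappa_j\one_{[n]\setminus X_u}.
\]
\item If $j-1=l^-$ for a level $l>j$, let $z$ be the ancestor of $u$ on level $l$. Let $Z$ be the set of rows that have left $X_z$ since $z$ created its current child. Add the \emph{correction} $\kappa_l\one_Z$ to $\pi$.
\item Create the child $v=\text{Plan}(j-1,P,\pi,\mu_u)$ and execute it.
\item For each call $z$ of which $v$ is a partner, if $P\not\subseteq X_z$, replace $X_z$ by $P\cup\Round(H,1/p)$. Here $H$ is the block of $(A/P)[e^{-\pi_z}]$ on $X_z\setminus P$, and $p$ is the parameter of the level of $z$.
\item If $\lambda=-K_j$, return. In this case $v$ is the \emph{last child} of $u$.
\end{enumerate}

Let $E_u$ be the set $P$ when $u$ returns, and let $\Lambda_u$ be the sum of the shifts on the path from the root to $u$. The set $X_u\setminus P$ only shrinks, so it lies in $V_u$ and its rows have mass $1$ in $\mu_u$. Whenever a child or partner of $u$ is created, $P\subseteq X_u$. The working plan of the root is always $[n]$.

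After the pass, MLP is applied to each pivot block $(A/P_v)_{V_v\setminus P_v,\,V_v\setminus P_v}$. The resulting orderings, concatenated, define $\Pi$ and the block structure of $D$.

\section{Analysis of multilevel pivoting}\label{sec:analysis}

\subsection{Reliability of the plans}

\begin{lemma}\label{lem:plan}
In Algorithm 1 we have $\mu_v\le1$, $\pi_v\ge\pi^\circ-a_j\ge\pi-a_j$ and $w_v\ge e^{-a_j}w$. In particular, $|\pi_v-\pi|\le a_j$ on rows with $\mu_i=1$. After step 3,
\begin{gather}
f_v(Y)\le f_v(V_v)+\eps_v-|Y\triangle V_v|\qquad\text{for all }Y\supseteq P,\label{eq:margin}\\
\eps_v\le p_j\big(k_j+|V_v\setminus P|+\|\mu^\circ\|_1\big).\label{eq:eps}
\end{gather}
If $j=0$, then after step 4 we have $\|T_{\pi_v}(P,V_v)\|\le1$, so $V_v$ is $0$-optimal.
\end{lemma}

\begin{proof}
Step 1 raises prices and keeps the weights. Step 3 does not lower the weights on $V$, and multiplies them by $p_j/e$ off $V$. Step 4 changes prices by $\ln(2n^2)$. This gives the first claims, since $\pi_v\le-\ln w_v$.

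By \eqref{eq:ppt} and Lemma \ref{lem:lev},
\[
f_{\pi^\circ}(Y)-f_{\pi^\circ}(V)\le\eps_v+\sum_{i\in Y\triangle V}\ln\big(\ell(\widehat T)_i/\nu_i\big).
\]
The change of prices in step 3 makes each term of the sum at most $-1$, which proves \eqref{eq:margin}. Inequality \eqref{eq:eps} is Lemma \ref{lem:round} combined with the stopping rule of step 2.

When the loop in step 4 stops, the principal minors of orders one and two of the transform have modulus at most $n$. Its entries are then at most $2n$ in modulus, and its norm is at most $2n^2$. The final change of prices divides it by $2n^2$.
\end{proof}

For a call $u$ that is neither the root nor on level $0$, define the \emph{deficit} of a set $Y\supseteq P_u$ by
\[
\Delta_u(Y)=f_u(V_u)+\eps_u-f_u(Y).
\]
By \eqref{eq:margin}, $Y$ is $\Delta_u(Y)$-optimal for $\pi_u$ over $P_u$, and $|Y\triangle V_u|\le\Delta_u(Y)$. On level $0$ we put $\Delta_u(E_u)=0$, and at the root we put $\Delta_u(X_u)=0$.

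The next lemma says that a plan survives the elimination of rows outside it. The coefficient of $\eps$ in its conclusion is exactly one, which keeps the errors from multiplying from level to level.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $X,E\supseteq P$ have nonsingular principal submatrices, and let $E$ be $\eps$-optimal for $\pi'$ over $P$. Let $K\ge0$, $h\ge1$, $p=e^{-h}$, $\kappa=5K+4h$ and $\lambda\ge-2K$. Suppose that
\[
\pi'\le\pi+\lambda+K\ \text{ on }X\setminus E,\qquad \pi'\ge\pi+\lambda+\kappa-K\ \text{ on }E\setminus X .
\]
Let $H$ be the block of $(A/E)[e^{-\pi}]$ on $X\setminus E$. Put $X'=X$ if $E\subseteq X$, and $X'=E\cup\Round(H,1/p)$ otherwise. Then
\[
f_\pi(X')\ge f_\pi(X)-\eps-2p|X\setminus E| .
\]
\end{lemma}

\begin{proof}
Let $N=|X\setminus E|$ and $d=|E\setminus X|$. We may assume $d\ge1$. Put $\pi''=\pi+\lambda$ on $X\setminus E$ and $\pi''=\pi+\lambda+\kappa-K$ on $E\setminus X$. Let $T'$ and $T''$ be the blocks of $T_{\pi'}(P,E)$ and $T_{\pi''}(P,E)$ on $X\triangle E$; prices elsewhere do not affect these blocks. By \eqref{eq:ppt},
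\[
f_\pi(X)-f_\pi(E)=\ln|\det T''|+\lambda(N-d)-(\kappa-K)d .
\]
By hypothesis $T''=T'[x]$ with $x\le e^K$, and \eqref{eq:phi} gives $\Phi(pT')\le\eps+p(N+d)$. Hence for $r\le2d$,
\[
\sum_{l\le r}\ln\sigma_l(T'')\le2d(K+h)+\eps+p(N+d).
\]
The block of $T''$ on $X\setminus E$ is $e^{-\lambda}H$, so $\sigma_{l+2d}(T'')\le e^{-\lambda}\sigma_l(H)$. With $N_0=\max\{N-d,0\}$ we obtain
\[
\ln|\det T''|\le2d(K+h)+\eps+p(N+d)-\lambda N_0+\sum_{l\le N_0}\ln\sigma_l(H).
\]
On the other hand, \eqref{eq:roundp} and $N-N_0\le d$ give
\[
f_\pi(X')-f_\pi(E)\ge-pN-dh+\sum_{l\le N_0}\ln\sigma_l(H).
\]
Since $\lambda(N-d-N_0)\le2Kd$, subtracting yields
\[
f_\pi(X)-f_\pi(X')\le\eps+2pN+d(5K+3h+1-\kappa)\le\eps+2pN.\qedhere
\]
\end{proof}

Let $v$ be a child or a partner of a call $u$ on level $j$. If $j$ is a junction and $v$ received a correction $\kappa_l\one_Z$, put $\pi'_v=\pi_v-\kappa_l\one_Z$ and $\xi=\kappa_l|Z|$. Otherwise put $\pi_v'=\pi_v$ and $\xi=0$. A set that is $\eps$-optimal for $\pi_v$ is $(\eps+\xi)$-optimal for $\pi_v'$. Note that $\pi'_v$ and $\xi$ depend on $u$.

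\begin{lemma}\label{lem:prices}
Let $X$ be the working plan of $u$ when $v$ is created, and let $\lambda=\Lambda_v-\Lambda_u$. Then $\lambda\ge-2K_j$, and
\[
\pi'_v\le\pi_u+\lambda+K_j\ \text{ on }X\setminus P_v,\qquad
\pi'_v\ge\pi_u+\lambda+\kappa_j-K_j\ \text{ off }X .
\]
If $v$ is a child of $u$, then on $W$ the vector $\pi'_v$ is within $a_{j-1}$ of the prices in step 2 of Algorithm 2.
\end{lemma}

\begin{proof}
The shifts on the path from $u$ to $v$ are at least $-K_j$ and $-K_i$, for levels $j^-<i<j$. Since $K_i\le\kappa_i$, we get $\lambda\ge-2K_j$.

A correction on this path comes from a call on the path, unless $j$ is a junction. In that case it has been removed from $\pi'_v$. A call on level $i$ adds $\kappa_i$ to a given row at most once along the path, either in step 2 or as a correction. The call $u$ adds $\kappa_j$ exactly to the rows off $X$.

By Lemma \ref{lem:plan}, planning on level $i$ lowers prices by at most $a_i$. This proves the lower bound. For the upper bound, a row of $X\setminus P_v$ has weight $e^{-\pi_u}$ in $u$. Apart from the shifts, the logarithm of its weight falls by at most $5\sum a_i+\sum\kappa_i\le K_j$ along the path. A price is at most minus the logarithm of the weight, so the upper bound follows. The last claim holds because the rows of $W$ have mass $1$.
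\end{proof}

\subsection{Upper bounds on sizes and deficits}

\begin{lemma}\label{lem:inv}
If $c_0$ is large enough, every call $u$, on level $j$ of tier $t$, has the following properties.
\begin{enumerate}
\item[(i)] $|V_u\setminus P_u|\le k_j$. If $j\ge1$, then $\|\mu_u\|_1\le200k_j$ and $\cN\big((A/V_u)[w_u]\big)\le8k_j$.
\item[(ii)] If $1\le j<J$, the set $E_u$ has deficit at most $e^{-c_0R_t/2}k_j\le\eta k_j$. So does the working plan at the creation of each partner.
\item[(iii)] If $u$ is neither the root nor a last child, then $|E_u\setminus P_u|\ge k_j/1250$.
\item[(iv)] The call $u$ has at most $10^4\,2^{j-i}$ descendants on level $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on time, so each claim may be used for earlier events. The root satisfies (i). Below, $u$ is a call on level $j\ge1$ of tier $t$, and we write $k=k_j$ and $a=a_{j-1}$.

\smallskip\noindent\emph{Corrections.} Suppose a child of $u$ receives a correction from a call $z$ on level $l$. Then $j$ is a junction, $l$ is regular of tier $t+1$, and $l=j-1+R$ with $R=R_{t+1}$. Since $Z\subseteq V_z\setminus X_z$, claim (ii) gives $|Z|\le2^Re^{-c_0R/2}k$. For $l^-<i\le l$ we have $i^-\ge l^-$, so \eqref{eq:param} gives
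\[
\kappa_i\le54c_0R^2+5\sum_{l^-<i'<i}\kappa_{i'} .
\]
Hence $\kappa_l\le54c_0R^26^R$. As $R\ge4R_t$, for large $c_0$ we conclude that
\begin{equation}\label{eq:xi}
\xi\le e^{-c_0R/4}k\le p_jk .
\end{equation}

\noindent\emph{Claim (i) for a new child $v$ of $u$.} Write $P=P_v$, $X=X_u$ and $y=|V_v\setminus P|$. We have $|P\setminus P_u|\le|X\setminus P_u|\le2k$.

On the rows outside $V_u\cup P$, the matrices $A/P$ and $A/V_u$ differ by rank at most $3k$. On these rows the weights passed to $v$ are at most $w_u$, because $\lambda+\kappa_j\ge0$. There are at most $k$ other rows outside $P$. Thus in Algorithm 1,
\begin{equation}\label{eq:start}
\cN(\widehat S)\le8k+3k+2k=26k_{j-1},\qquad \|\mu^\circ\|_1\le817k_{j-1},
\end{equation}
where the second bound uses Lemma \ref{lem:lev}. By \eqref{eq:eps} and \eqref{eq:xi}, the plan $V_v$ is $\eps'$-optimal for $\pi'_v$ with $\eps'\le\eta(k+y)$.

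Let $d=|V_v\setminus X|$. If $u$ is the root, then $d=0$. Otherwise apply Lemmas \ref{lem:prices} and \ref{lem:exchange} with $E=V_v$. They give a set $X'\supseteq V_v$ with $\Delta_u(X')\le\Delta_u(X)+\eps'+2p_jk$. Therefore
\[
d\le|X'\setminus V_u|+|V_u\setminus X|\le\Delta_u(X')+\Delta_u(X)\le4\eta(k+y).
\]

Let $H$ be the block of $(A/P)[e^{-\pi'_v}]$ on $V_v\setminus P$. The principal minors of $H^{-1}$ have modulus at most $e^{\eps'}$. By \eqref{eq:phi} with $\nu=1/10$, at most $\eps'+y/20$ singular values of $H$ are below $1/100$.

We now count the other singular values of $H$. The matrix $B$ of Algorithm 2 is the sum of its $120$ blocks on pairs of parts, minus $14$ times the sum of its $16$ blocks on single parts. Weyl's inequality gives $\sigma_{136m+1}(B)\le344\sigma\le344e^{\lambda+2a}$. On $W\setminus Q$ we have $\pi'_v\ge\pi_u+\lambda+3a$. So the block of $H$ on $V_v\cap(W\setminus Q)$ has at most $136m$ singular values above $344e^{-a}$, which is less than $1/100$. Restoring the remaining rows of $H$, of which there are at most $|Q|+d$, gives
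\[
y\le\eps'+y/20+136m+2|Q|+2d\le y/20+9\eta(k+y)+0.068k+k/4+4 .
\]
Hence $y\le k/2=k_{j-1}$.

Suppose that $j-1\ge1$, and put $p=p_{j-1}$. Now \eqref{eq:eps} gives $\eps_v\le819pk_{j-1}$. The block of $\widehat T$ off $V_v$ is $pY$, where $Y=(A/V_v)[w]$, and $\cN(Y)\le27k_{j-1}$ by \eqref{eq:start}. Treating the singular values of $pY$ below and above $1/4$ separately, we get
\[
\cN(pY)\le\tfrac14\cN(Y)+40\,\Phi(pY)\le\tfrac14\cN(Y)+40\,\eps_v\le8k_{j-1}.
\]
Since $(A/V_v)[w_v]=pY/e$, this proves the bound on $\cN$ in (i). It also gives $\cN(\widehat T)\le10k_{j-1}$, and hence $\|\mu_v\|_1\le(1+817p+160)k_{j-1}+1\le200k_{j-1}$.

\smallskip\noindent\emph{Claim (iv).} At any moment, $u$ has eliminated at most $3k$ rows. Indeed, at most $(1+\eta)k$ were eliminated before its current partner began, and by induction on the level that partner has eliminated at most $3k/2$.

Let $n_i$ be the number of descendants created so far on level $i$, with $n_j=1$. Those that have finished and are not last children eliminate disjoint sets, each of size at least $k_i/1250$. Each call has at most one other child. Thus $n_i\le3750\cdot2^{j-i}+n_{i+1}$, which gives (iv).

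\smallskip\noindent\emph{Claim (ii).} Initially $\Delta_u(X_u)=\eps_u\le819p_jk$. Consider a partner $v$ that is not the final one. By Lemmas \ref{lem:prices} and \ref{lem:exchange}, the update in step 5 increases the deficit of $X_u$ by at most $\Delta_v(E_v)+\xi+2p_jk$.

The final partner $v$ is reached through last children, so $-2K_j\le\Lambda_v-\Lambda_u\le-K_j$. Let $X$ be the working plan at its creation. Lemma \ref{lem:prices} gives $\pi'_v\le\pi_u$ on $X\setminus P_v$ and $\pi'_v\ge\pi_u$ off $X$. Since $E_u=E_v$,
\[
f_u(X)-f_u(E_u)\le f_{\pi'_v}(X)-f_{\pi'_v}(E_v)\le\Delta_v(E_v)+\xi .
\]
By (iv), $u$ has at most $10^42^{R_t}$ partners. So every deficit in (ii) is at most
\[
4\cdot10^4\,2^{R_t}p_jk_j+\sum_{v}\Delta_v(E_v),
\]
where the sum is over the finished partners. Apply the same inequality to these partners, and continue down the chain $j,j^-,\dots$ to level $0$, where the deficits vanish. By (iv), a level of tier $t'$ in the chain contributes at most $4\cdot10^8\,2^{R_{t'}}e^{-c_0R_{t'}}k$. For large $c_0$ the total is at most
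\[
4\cdot10^8\,k\sum_{t'\ge t}(2^{R_{t'}}+1)\,2^{R_{t'}}e^{-c_0R_{t'}}\le e^{-c_0R_t/2}k .
\]

\noindent\emph{Claim (iii) for a child $v$ of $u$ that is not last.} Here $\lambda=\ln\sigma-2a$, so $\pi'_v\le\pi_u+\ln\sigma-a$ on $Q$. The block of $(A/P_v)[e^{-\pi'_v}]$ on $Q$ therefore has at least $m+1$ singular values that are at least $e^a/2\ge e/\eta$. By (ii) and \eqref{eq:xi}, $E_v$ is $2\eta k$-optimal for $\pi'_v$. By \eqref{eq:count}, at most $3\eta k$ such singular values remain when $v$ returns. Hence
\[
|E_v\setminus P_v|\ge m+1-3\eta k\ge k/2500=k_{j-1}/1250.\qedhere
\]
\end{proof}

In particular, a pass terminates, and each call has at most $2\cdot10^4$ children.

\subsection{Upper bounds on the block factorization}

By Lemma \ref{lem:plan} and steps 2 and 3 of Algorithm 2, a child $v$ of $u$ on level $i$ satisfies
\begin{equation}\label{eq:step}
\pi_v\ge\pi_u+(\Lambda_v-\Lambda_u)-g_i,\qquad w_v\ge w_u\,e^{-(\Lambda_v-\Lambda_u)-g_i}.
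\end{equation}
Summing from the root and using $\pi_v\le-\ln w_v$, we get
\begin{equation}\label{eq:range}
|\pi_v-\Lambda_v|\le\Gamma\qquad\text{for every call }v .
\end{equation}
It remains to bound $\Lambda_v$ and $\Gamma$.

\begin{lemma}\label{lem:height}
Every call has $\Lambda_v\le\ln(2\|A\|)+C_1\Gamma$, where $C_1=2\cdot10^4+2$.
\end{lemma}

\begin{proof}
At the root $\Lambda=0\le\ln(2\|A\|)$. We prove by induction on time that if $v$ is on level $i$ and is the $q$th child of its parent $u$, then
\begin{equation}\label{eq:height}
\Lambda_v\le\ln(2\|A\|)+C_1\sum_{i<l<J}g_l+q\,g_i .
\end{equation}
If $v$ is a last child, then $\Lambda_v\le\Lambda_u$ and we are done. Otherwise
\begin{equation}\label{eq:shift}
\Lambda_v\le\Lambda_u+\ln\big(2\sigma_{m+1}(B)\big)-2a_i ,
\end{equation}
where $B$ is the matrix in the step of $u$ that creates $v$. Put $k=k_{i+1}$ and $P=P_v$, and note that $3\eta k<m+1$.

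\smallskip\noindent\emph{Case 1: $q>1$.} The previous child $v'$ ended at $P$, and $P$ is $2\eta k$-optimal for $\pi'_{v'}$. Let $\lambda'$ be the shift of $v'$. On $W$ we have $\pi'_{v'}\le\pi_u+\lambda'+5a_i$. So \eqref{eq:count} applies to $e^{-\lambda'-5a_i}B$, and \eqref{eq:shift} gives $\Lambda_v\le\Lambda_{v'}+4a_i\le\Lambda_{v'}+g_i$.

\smallskip\noindent\emph{Case 2: $q=1$.} Let $z$ be the first call on the path from $u$ to the root that is not a first child. Then $P_z=P$. If $z$ is the root, then $P=\emptyset$, and \eqref{eq:step} gives $\|B\|\le\|A\|\exp(-\Lambda_u+\sum_{l>i}g_l)$. Together with \eqref{eq:shift}, this proves \eqref{eq:height}.

Otherwise let $z$ be on level $r$, let $z'$ be its previous sibling, and put $G=\sum_{i<l\le r}g_l$. Let $u'$ be the final call on level $i+1$ in the subtree of $z'$. It ended at $P$, and $\Lambda_{u'}\le\Lambda_{z'}$. By Lemma \ref{lem:inv}(i) and (ii), and by \eqref{eq:phi},
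\[
\Phi\big(\tfrac{\eta}{200}(A/P)[w_{u'}]\big)\le2\eta k .
\]
Let $w$, $\widehat S$ and $\pi^\circ$ be the quantities in step 1 of Algorithm 1 for $z$. Applying \eqref{eq:step} from the parent of $z$ down to $u'$ shows that $w\le w_{u'}e^{\Lambda_{z'}-\Lambda_z+G}$. Thus $\Phi(\widehat S/\theta)\le2\eta k$ for
\[
\theta=\max\{1,\ (200/\eta)\,e^{\Lambda_{z'}-\Lambda_z+G}\}.
\]
Since $\mu^\circ\ge\ell(\widehat S)$, Lemma \ref{lem:lev} shows that the principal minors of $\theta^{-1}(A/P)[e^{-\pi^\circ}]$ have modulus at most $e^{2\eta k}$. By Lemma \ref{lem:plan} and \eqref{eq:step}, $\pi_u\ge\pi^\circ+\Lambda_u-\Lambda_z-G$. So \eqref{eq:count} applies to $\theta^{-1}e^{\Lambda_u-\Lambda_z-G}B$. For large $c_0$, the term $2a_i$ in \eqref{eq:shift} absorbs the constants, and we obtain
\[
\Lambda_v\le\max\{\Lambda_z,\Lambda_{z'}\}+2G .
\]
Now \eqref{eq:height} for $z$ and $z'$ gives \eqref{eq:height} for $v$.
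\end{proof}

\begin{lemma}\label{lem:gamma}
$\Gamma=O(7^{\log^*n}\ln n)$.
\end{lemma}

\begin{proof}
In a complete copy of $\cW_{t+1}$, the number of letters $t$ times $R_t$ is at most twice the length. In an initial segment of a copy, it is at most the length plus $R_t$. At most one copy is cut off at level $J$, and $R_t\le J$ for $t\le\tau$. So the number of levels of tier $t$ is at most $3J/R_t$, and
\[
\alpha:=\sum_{i=0}^Ja_i=O\big((\tau+1)\ln n\big).
\]
Let $S_t$ be the sum of $\kappa_j$ over the levels of tier at most $t$, with $S_{-1}=0$. The intervals $[j^-,j)$ belonging to levels of one tier are disjoint, and levels strictly between $j^-$ and $j$ have lower tier than $j$. Hence \eqref{eq:param} gives $S_t\le6S_{t-1}+29\alpha$. It follows that $\Gamma\le5\alpha+2S_\tau=O(6^\tau(\tau+1)\ln n)$, and we know that $\tau\le\log^*n$.
\end{proof}

\begin{lemma}\label{lem:block}
A pass divides $[n]$ into pivot blocks of order at most $b$. For each call $v$ on level $0$, write $A/P_v=\left(\begin{smallmatrix}B&C^T\\ C&H\end{smallmatrix}\right)$, where $B$ is the pivot block. Then $B$ is nonsingular, and
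\[
\|CB^{-1}\|\le e^\Gamma,\qquad \|A/V_v\|\le2e^{(C_1+1)\Gamma}\|A\| .
\]
\end{lemma}

\begin{proof}
The order of $B$ is bounded by Lemma \ref{lem:inv}(i), and $B$ is nonsingular because $f_v(V_v)$ is finite. By Lemma \ref{lem:plan}, $\|T_{\pi_v}(P_v,V_v)\|\le1$. Undoing the scaling and using \eqref{eq:range}, we get $\|CB^{-1}\|\le e^\Gamma$ and $\|A/V_v\|\le e^{\Lambda_v+\Gamma}$. Lemma \ref{lem:height} gives the stated bound.

The final call on level $0$ is reached through last children, so it has $\Lambda_v\le0$ and $\|A/V_v\|\le e^\Gamma$. The inverse of a nonempty Schur complement is a submatrix of $A^{-1}$, so such a complement has norm greater than $e^\Gamma$. Hence $V_v=[n]$.
\end{proof}

\subsection{Upper bounds on the growth factors and on $L$}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every nonsingular symmetric $A\in\mathbb R^{n\times n}$ with $n\ge2$, MLP gives a factorization $\Pi A\Pi^T=LDL^T$ with diagonal blocks of order one or two and
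\[
\max\{\rho_{\rm elem},\ \rho_{\rm col},\ \|L\|_2\}\le n^{C\cdot7^{\log^*n}} .
\]
\end{theorem}

\begin{proof}
Let $\gamma(n)$ be the supremum of $\|L\|$ and of $\|A^{(k)}\|/\|A\|$ over all inputs of order at most $n$. The value $\gamma(n_0)$ is finite by the bounds for the Bunch--Parlett algorithm \cite{BP}.

Let $n>n_0$, and consider one pivot block $B$ of the pass. Put $S=A/P_v$ and $Y=CB^{-1}$. If $E$ is a set of rows of $B$ eliminated in the recursive ordering, then, with zero padding,
\[
S/E=\begin{pmatrix}0&0\\0&A/V_v\end{pmatrix}+\begin{pmatrix}I\\ Y\end{pmatrix}(B/E)\begin{pmatrix}I\\ Y\end{pmatrix}^{T}.
\]
The corresponding block column of $L$ is, up to the order of its rows, $\left(\begin{smallmatrix}I\\ Y\end{smallmatrix}\right)L_B$, where $L_B$ is the triangular factor of $B$. Since $\|B\|\le\|S\|$, Lemmas \ref{lem:block} and \ref{lem:gamma} give
\[
\ln\gamma(n)\le O(7^{\log^*n}\ln n)+\ln\gamma(b).
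\]
As $\ln b\le(1-\delta/2)\ln n$, summing a geometric series gives $\ln\gamma(n)=O(7^{\log^*n}\ln n)$. Both growth factors are at most $n\gamma(n)$.
\end{proof}

\begin{corollary}\label{cor:lu}
For every nonsingular $M\in\mathbb R^{n\times n}$, MLP yields permutation matrices $\Pi_1,\Pi_2$ such that Gaussian elimination on $\Pi_1M\Pi_2$ has element growth and multipliers at most $n^{O(7^{\log^*n})}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to $A=\left(\begin{smallmatrix}0&M\\ M^T&0\end{smallmatrix}\right)$. Every nonsingular pivot of order at most two pairs a row of $M$ with a column of $M$. Eliminating it performs one step of Gaussian elimination on $M$ and preserves the form of $A$.
\end{proof}

On matrices of this form the Bunch--Parlett algorithm performs complete pivoting on $M$. With suitable tie-breaking, its growth is therefore $n^{\Omega(\log n)}$ on the examples of \cite{SU}. So the bound of Theorem \ref{thm:main} could not have come from a sharper analysis of that algorithm.

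\subsection{Operation counts}

We count exact arithmetic operations and comparisons. Scalar square roots, exponentials and logarithms count as one operation each.

\begin{theorem}\label{thm:cost}
With Strassen multiplication \cite{Strassen} and a suitable absolute constant $\delta$, MLP finds $\Pi$ and the block structure of $D$ in $O(n^3/\log n)$ operations. The whole factorization then costs $n^3/3+o(n^3)$ operations. With classical multiplication, $O(n^{3+\delta'})$ operations suffice for any fixed $\delta'>0$, and the constant $C$ in Theorem \ref{thm:main} then depends on $\delta'$.
\end{theorem}

\begin{proof}
Let $\omega$ be $\log_27$ or $3$. Inverses, Schur complements and principal pivot transforms cost $O(n^\omega)$ \cite{BH}, and $\ell(T)$ needs $O(\log n)$ inversions.

For $\Round$, let $G=(I+\ii\diag(\nu)T)^{-1}$. By the Sherman--Morrison formula, the row replacements in Lemma \ref{lem:round} amount to Gaussian elimination without interchanges on $G-\Theta$. Here $\Theta$ is diagonal, and $\Theta_{ii}\in\{0,1\}$ is chosen when the $i$th pivot is reached. Recursive block elimination does this in $O(n^\omega)$ operations.

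For step 1 of Algorithm 2, compute the characteristic polynomial of each $B_{Q'Q'}^2$ in $O(n^\omega\log n)$ operations \cite{KG}. Let $e_l$ be the elementary symmetric functions of its roots. If $e_{m+1}=0$, then $\sigma_{m+1}=0$. Otherwise $e_{m+1}/e_m$ is within a factor $n$ of $\sigma_{m+1}^2$. Then $O(\log n)$ root counts by Descartes' rule, at $O(n^2)$ operations each, locate $\sigma_{m+1}$ within a factor $2$.

Next we count the repetitions of step 2 of Algorithm 1. By Lemma \ref{lem:lev}, no set has value above $f_{\pi^\circ}(P)+\Phi(\widehat S)$. If the step is repeated at all, its first execution reaches the value $f_{\pi^\circ}(P)+\Phi(p_j\widehat S)-p_j\|\mu^\circ\|_1$ or more. We have $\Phi(\widehat S)-\Phi(p_j\widehat S)\le(h_j+1)\cN(\widehat S)$, so by \eqref{eq:start} only $O(h_jk_j)$ remains to be gained. There are therefore $O(h_j/p_j)=e^{O(c_0J)}$ repetitions. A pass has $O(2^J)$ calls, and $J\le\delta\log_2n+1$. Apart from step 4 of Algorithm 1, it costs $n^{\omega+O(c_0\delta)}$ operations.

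Step 4 makes at most $\eps_v/\ln n$ exchanges and moves the plan by at most $\eps_v$ rows, by \eqref{eq:margin}. The final plan has at most $b$ new rows, so \eqref{eq:eps} and \eqref{eq:start} give $\eps_v\le p_0(819b+\eps_v)$, and hence $\eps_v\le b$. Each exchange needs a scan and an update of rank at most two, which cost $O(n^2)$. Over all $O(n/b)$ calls on level $0$ this comes to $O(n^3/\log n)$.

Finally, the pivot blocks have orders at most $b$ that sum to $n$. By induction, the recursion costs $O(nb^2)$ with Strassen multiplication, and $O(nb^{2+\delta'})$ with classical multiplication. Taking $\delta$ small proves both bounds. Once the pivots are known, the usual elimination costs $n^3/3+O(n^2)$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that symmetric interchanges alone can hold the growth factor and the multipliers of a block $LDL^T$ factorization to $n^{O(7^{\log^*n})}$. This replaces the bounds $n^{\Theta(\log n)}$ of complete and randomized complete pivoting. The strategy is deterministic, and with fast multiplication in the pivot search it leaves the leading cost unchanged.

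Three questions remain. First, we have not proved that polynomial growth can be achieved in polynomial time, nor that a symmetric permutation with polynomial growth always exists. In our argument each tier multiplies the exponent by a constant, and about $\log^*n$ tiers are needed to control the accumulated deficits. Second, we have not analyzed rounding errors in the pivot search. Third, it would be useful to know whether a version with a few levels and moderate constants improves on existing strategies in practice.

\end{document}
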